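\documentclass[11pt,oneside]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb,hyperref}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\renewcommand{\P}{\mathbb P}
\newcommand{\D}{\mathbb D}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\newcommand{\hk}{hyper--K\"ahler }
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\pr}{pr}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thmintro}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\title{Lagrangian fibrations with integral fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify, in every dimension, the projective \hk manifolds that carry a Lagrangian fibration with integral fibers, assuming that $b_2\ge 7$ and $b_2\not\equiv 6 \bmod 8$. The smooth fibers are necessarily principally polarized, and the manifold is of K3$^{[n]}$ or OG$10$-type. As an application, under the same assumption on $b_2$, we show that the Shafarevich--Tate group is connected and prove Sacc\`a's conjecture that compactifying a torsor over the relative Albanese does not change the deformation type.
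\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the following question:

\begin{question}
Let $f:X\to B$ be a Lagrangian fibration of a projective \hk manifold, all of whose fibers are integral. Which deformation types can $X$ have? Can the deformation type change when $f$ is twisted by a torsor?
\end{question}

For such a fibration, Arinkin and Fedorov \cite{AF} construct a smooth group scheme $A\to B$ acting on $X$, the relative Albanese. Sacc\`a \cite[Thm 6.13]{S} proves that every quasi-projective $A$-torsor has a smooth \hk compactification, \'etale locally isomorphic to $X$ over $B$. This is a general construction of smooth \hk manifolds, and she expects it to preserve the deformation type. The case of the trivial torsor is recorded as Conjecture 2 in \cite{Bai}. The known examples with integral fibers come from linear systems on K3 surfaces and from hyperplane sections of cubic fourfolds \cite{LSV}.

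Our first result says that there are no others, provided that
\begin{equation}\label{hyp}
b_2(X)\ge 7\qquad\text{and}\qquad b_2(X)\not\equiv 6 \bmod 8 .
\end{equation}

\begin{thmintro}\label{thm1}
Let $X$ be a projective \hk manifold of dimension $2n\ge4$ satisfying \eqref{hyp}, and let $f:X\to B$ be a Lagrangian fibration with integral fibers. Then the generic fiber $A_\eta$ of the relative Albanese is principally polarized, and one of the following holds:
\begin{enumerate}
\item $X$ is of K3$^{[n]}$-type. If $n\ge3$, then $A_\eta$ is the Jacobian of the generic curve of a primitive complete linear system on a K3 surface.
\item $n=5$, $X$ is of OG$10$-type, and $A_\eta$ is the intermediate Jacobian of the generic hyperplane section of a smooth cubic fourfold.
\end{enumerate}
\end{thmintro}

The second result is Sacc\`a's conjecture, in the same range.

\begin{thmintro}\label{thm2}
Let $f:X\to B$ be as in Theorem \ref{thm1}. Then the analytic Shafarevich--Tate group of $f$ is connected. The \hk compactification of any quasi-projective $A$-torsor is deformation equivalent to $X$, and $f$ has a $C^\infty$ section.
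\end{thmintro}

We assume nothing about the dimension, the polarization type, or the singularities of the fibers. Condition \eqref{hyp} holds for all known \hk manifolds of dimension at least four, which have $b_2=7,8,23$ or $24$. We have not been able to remove it, so the cases $b_2=4,5$ and $b_2\equiv6\bmod 8$ are not settled here. For $n\ge10$ one has $b_2\le23$ by \cite{FWZ4}, and the omitted values are $4,5,6,14,22$. The condition enters only through Theorem \ref{thm-pol}.

The proof studies the restriction of $f$ to lines in $B=\P^n$. A discrepancy computation shows that the N\'eron model over a general line through any point is connected. It follows that the variable Mordell--Weil lattice of a line either splits off orthogonally or is governed by an irreducible root system. We then compare two integer-valued polynomials: the Riemann--Roch polynomial of $X$, and the intersection number of the zero section with its continuous translates. Their leading coefficients are $d/n!$ and $1/(d\,n!)$, where $d$ is the degree of the polarization. Together with the root system, they rule out the splitting and force $d=1$. Finally, type $\mathsf A$ leads to K3 surfaces, type $\mathsf E$ to cubic fourfolds, and type $\mathsf D$ does not occur.

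\subsection*{Relation to other work}
Shafarevich--Tate groups are studied in general in \cite{AR,Ab}, and for the two known families in \cite{Mk2,DMS}. Bai \cite{Bai} proves that twists by torsion classes are deformation equivalent when both fibrations have $C^\infty$ sections, and asks whether integral fibers guarantee such a section.

Earlier classification results start from more information. Markushevich \cite{Mar} and Sawon \cite{Saw} assume that the fibers are Jacobians. Debarre, Huybrechts, Macr\`i and Voisin \cite{DHMV} treat fourfolds with a principal polarization; our use of the integrality of the Riemann--Roch polynomial goes back to their paper. Fu, Wang and Zheng show that $b_2=23$ characterizes K3$^{[n]}$-type for $n=2,3$ and for $n\ge10$ \cite{FWZ2,FWZ3,FWZ4}.

We borrow several ideas from \cite{FWZ4}: the finiteness of the monodromy on lines, the roots attached to tangent lines, the evaluation of sections at a point, and the blow-up computation in Section \ref{sec-eval}. That paper works with $n\ge6$ and Picard number two, so we prove the versions we need. The link between Gauss maps and Weyl groups is due to Kr\"amer \cite{Kr}. What we add is the use of integral fibers in Sections \ref{sec-alb}--\ref{sec-pol}, and a treatment of the root systems that works in all dimensions, including that of OG$10$.

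\subsection*{Structure of the paper}
Section \ref{sec-alb} describes the local monodromy of $A$. Section \ref{sec-lines} constructs the root system, and Section \ref{sec-pol} shows that the polarization is principal. Section \ref{sec-eval} studies the subvarieties of a fiber swept out by sections over lines. Section \ref{sec-class} classifies the fibrations with a section. In Section \ref{sec-tors} we pass to torsors and prove Theorems \ref{thm1} and \ref{thm2}.

\section{The relative Albanese and its monodromy}\label{sec-alb}

Let $f:X\to B$ be a Lagrangian fibration with integral fibers, where $X$ is projective \hk of dimension $2n\ge4$, with symplectic form $\sigma$. The base is smooth \cite[\S5]{S}, so $B=\P^n$ by \cite{Hw}. By \cite[Thm 6.13, Prop. 6.15]{S}, $A$ has a projective \hk compactification with the same fibers and Betti numbers as $X$. \emph{Until Section \ref{sec-tors} we replace $X$ by this compactification.} Thus $f$ has a section $O$, and $A$ is the locus where $f$ is smooth.

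Let $\ell=f^*c_1(\mc O(1))$, let $\Delta$ be the discriminant, and let $j:U=B\setminus\Delta\to B$ be the inclusion. If $\mc A$ is the sheaf of holomorphic sections of $A$, then $\sigma$ gives an exponential sequence
\begin{equation}\label{exp}
0\to\Lambda\to\Omega^1_B\to\mc A\to0 ,
\end{equation}
where $\Lambda$ consists of closed forms and has stalks $H_1(A_b,\Z)$. We also write $\Lambda$ for its restriction to $U$ and for a general stalk. Let $\Lambda^*$ be the dual local system, and set $V=\Lambda_\Q$. We use two known facts.

\begin{enumerate}
\item[(F1)] The monodromy invariants of $\bigwedge^\bullet V^*$ are the polynomials in a polarization $\theta$ \cite[Thm 0.4]{SY}. We take $\theta$ integral and primitive, and set $d=\theta^n/n!$.
\item[(F2)] A general singular fiber, being reduced, is of type I, II, III or IV. The local monodromy $\tau$ is a transvection in type I. In the other types it has order $6,4,3$ respectively, and $\rk(\tau-1)=2$. In types I and II the fiber has transversal nodes, respectively cusps, and its normalization is a $\P^1$-bundle over an abelian variety. See \cite{HO}, \cite[Thm 5.1.1, \S6.2]{Kim}, and the summary in \cite[\S2.2]{FWZ1}.
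\end{enumerate}

The main point of this section is the following consequence of irreducibility.

\begin{lemma}\label{lem-neron}
Let $b\in B$, and let $z$ be the monodromy around $b$ in a general line through $b$. Then $\Lambda/(z-1)\Lambda$ is torsion free. The invariants of $z$ coincide with those of the whole local monodromy group at $b$, and with the stalk $\Lambda_b$. In particular, $\Lambda=j_*j^*\Lambda$ and $\Lambda/p=j_*j^*(\Lambda/p)$ for every prime $p$.
\end{lemma}

\begin{proof}
Let $\mc O_E$ be the local ring of the exceptional divisor of the blow-up of $b$. Its inertia group acts through $z$. Let $\mc N$ be the N\'eron model of $A_\eta$ over $\mc O_E$, and let $i\ge0$ be the order of vanishing of the Jacobian of $A_{\mc O_E}\to\mc N$.

Up to a unit, $\sigma^n$ is the product of a volume form on $B$ and a generator of the invariant $n$-forms of $A/B$. So it vanishes to order $n-1-i$ along \emph{every} component of the special fiber of $\mc N$. Each component is therefore a divisor over $X$ of discrepancy $n-1-i$, with center in $X_b$. Now $X$ is smooth and $X_b$ is irreducible of codimension $n$. Hence such a divisor has discrepancy at least $n-1$, with equality only for the blow-up of the generic point of $X_b$. It follows that $i=0$ and that the special fiber is irreducible, so $\mc N=A_{\mc O_E}$.

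By \cite[IX, \S\S2, 11]{SGA7}, the torsion of $\Lambda/(z-1)\Lambda$ is the component group of $\mc N$, which is trivial, and $\Lambda^z$ has the same rank as $\Lambda_b$. By \eqref{exp} and continuity, $\Lambda_b$ is saturated in $\Lambda$. It is fixed by the local monodromy group, so the three lattices agree. The last claim follows, since $(\Lambda/p)^z=\Lambda^z/p$.
\end{proof}

We normalize the intersection complex $IC(V)$ so that it begins in degree $0$.

\begin{lemma}\label{lem-inv}
\begin{enumerate}
\item For every prime $p$, neither $\Lambda/p$ nor $\Lambda^*/p$ has a non-zero invariant.
\item $V_\R$ is irreducible.
\item $\mc H^1(IC(V))=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Every component of $f^{-1}(\Delta)$ meets $O$ transversally at a general point of the intersection. So the coinvariants of $\Lambda$ equal $H_1(X,\Z)=0$, which settles $\Lambda^*/p$. By Lemma \ref{lem-neron}, a non-zero invariant of $\Lambda/p$ gives a $p$-torsion section of $A$ disjoint from $O$. Translation by any continuous section of $A$ is locally over $B$ isotopic to the identity. It acts trivially on each $R^if_*\Z$, and hence unipotently on $H^*(X,\Q)$. A torsion section thus acts trivially, and we would get $O^2=0$. But $O^2=\pm(n+1)$.

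(2) If $V_\R$ is reducible, then semisimplicity and the uniqueness of $\theta$ give $V_\R=V_1\oplus V_1^*$. Every Jordan block of a local monodromy then occurs an even number of times. This contradicts (F2), as $\Delta\neq\emptyset$ by (1).

(3) By the decomposition theorem, $\mc H^1(IC(V))_b\oplus\Q$ embeds in $H^{2n}(X_b,\Q)=\Q$.
\end{proof}

Move the line of Lemma \ref{lem-neron} slightly off $b$, and let $\D$ be its intersection with a small ball around $b$. We call $\D$ a \emph{nearby disc} at $b$. The fundamental group of $\D\setminus\Delta$ surjects onto the local fundamental group of $U$ \cite{HL}. Write $z=\tau_1\cdots\tau_m$, where the $\tau_i$ are the monodromies at the points of $\D\cap\Delta$, and set $N_i=(\tau_i-1)\Lambda$. Then
\begin{equation}\label{disc}
H^1_c(\D,\Lambda)\cong\ker\big(\textstyle\bigoplus N_i\to\Lambda\big),\qquad
H^2_c(\D,\Lambda)=\Lambda/\textstyle\sum N_i .
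\end{equation}

\begin{lemma}\label{lem-disc}
The map $H^1_c(\D,\Lambda)\to H^1(\D,\Lambda)$ is an isomorphism, and $H^2_c(\D,\Lambda)$ is torsion free. The same holds for $j_*\Lambda^*$.
\end{lemma}

\begin{proof}
Consider the exact sequence
\[
H^0(\D)\to H^0(\partial\D)\to H^1_c(\D)\to H^1(\D)\to H^1(\partial\D)\to H^2_c(\D)\to0 .
\]
By Lemma \ref{lem-neron}, the first map is an isomorphism. By the same lemma, $H^1(\partial\D)=\Lambda/(z-1)\Lambda$ is torsion free of the same rank as $H^2_c(\D)$, so it maps isomorphically onto it. Both properties pass to the dual local system.
\end{proof}

\section{Restriction to lines}\label{sec-lines}

In this section we attach a root system to $f$. For a general line $L\subset B$, set
\[
H=H^1(L,\Lambda),\qquad H^*=H^1(L,j_*\Lambda^*),\qquad \delta=\sum_{s\in L\cap\Delta}\rk(\tau_s-1).
\]
These groups are the middle cohomology of $\Lambda\to\bigoplus_s(\tau_s-1)\Lambda\to\Lambda$ and of the dual complex. By Lemma \ref{lem-inv}, the first map is split injective and the second is onto. So $H$ and $H^*$ are dual lattices of rank $\delta-4n$. The polarization embeds $H$ in $H^*$ and defines a symmetric form $(\,,)$ on $H$.

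By \eqref{exp}, $H$ is the group of homotopy classes of continuous sections of $A_L$, and the holomorphic sections are its Hodge classes. We choose the sign of $(\,,)$ so that it restricts to the height pairing on them. Thus, if $M\in H^2(X_L,\Q)$ restricts to $\theta$ on the fibers, then $x\mapsto\deg x^*M$ is quadratic with leading part $(x,x)/2$.

We scale the Beauville--Bogomolov form $q$ so that $q(\ell,M)=1$ whenever $M\in H^2(X,\Q)$ restricts to $\theta$. The Fujiki relation then reads
\begin{equation}\label{fujiki}
\frac1{(2n)!}\int_X\alpha^{2n}=\frac d{n!}\Big(\frac{q(\alpha)}2\Big)^n .
\end{equation}
Let $G$ be the monodromy group of $H$ as $L$ varies. Let $T_\Q\subset H_\Q$ be the invariant subspace and let $W$ be its orthogonal complement. Set
\[
T=H\cap T_\Q,\qquad T'=H^*\cap T_\Q,\qquad R=H\cap W,\qquad r=\dim W,\qquad t=b_2(X)-2 .
\]

\begin{prop}\label{prop-lines}
\begin{enumerate}
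\item $T'\cong\ell^\perp/\Z\ell$, where $\ell^\perp\subset H^2(X,\Z)$, and $(\,,)=-q$ on it. In particular $T$ has signature $(t-2,2)$, and $t+r=\delta-4n$.
\item Restriction identifies $H^1(B,\Lambda)$ with $T$.
\item $W$ is positive definite of type $(1,1)$, the group $G$ is finite, and $W_\R$ is zero or irreducible.
\end{enumerate}
\end{prop}

\begin{proof}
The total space of the family of the $X_L$ is a projective bundle over $X$. By the invariant cycle theorem, $T_\Q$ is the image of $(\ell^\perp/\ell)_\Q=IH^1(B,V)$. Computing $\int y^2\ell^{n-1}M^{n-1}$ by \eqref{fujiki} gives $(y,y)=-q(y)$ for $y\in\ell^\perp$, so this space injects.

The map $\pi_1(L\cap U)\to\pi_1(U)$ is onto. By inflation--restriction, $H^1(U,\Lambda)$ is a saturated subgroup of $H^1(L\cap U,\Lambda)$. So is $H$, by Lemma \ref{lem-neron}, and the same holds for $\Lambda^*$. The group $H^1(U,\Lambda^*)$ consists of the classes in $H^2(X_U,\Z)$ that vanish on a fiber and on $O$. The cokernel of $H^2(X,\Z)\to H^2(X_U,\Z)$ is torsion free, because residues embed it in an $H^1(-,\Z)$. This proves (1).

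Likewise, any $x\in T$ extends to $U$. On a nearby disc at any point $b$, it vanishes rationally by Lemma \ref{lem-inv}(3). It then vanishes integrally, since $H^1(\D,\Lambda)$ is torsion free by \eqref{disc} and Lemma \ref{lem-disc}. So $x$ vanishes near every $b$, which proves (2).

By \cite{Mat}, $h^{0,2}(H)=h^1(L,\Omega^1_B|_L)=1$. Hence $W$ has type $(1,1)$ and is definite, and $G$ is finite. Over the lines in a general plane, $W$ is the non-constant part of the Radon transform of $IC(V)$. This transform is an equivalence modulo constant sheaves \cite{Br}, so Lemma \ref{lem-inv}(2) gives (3).
\end{proof}

The orthogonal projections of $H$ define the \emph{glue group}
\[
\Gamma=H/(T\oplus R)\cong \pr_W(H)/R\cong \Hom(T',\Z)/T .
\]

\begin{lemma}\label{lem-summand}
If $R$ contains a non-zero orthogonal direct summand of $H$, then $\Gamma=0$.
\end{lemma}

\begin{proof}
The definite lattice $R$ is uniquely an orthogonal sum of indecomposable lattices \cite[105:1]{OM}. Those which are orthogonal summands of $H$ span a non-zero $G$-invariant subspace, hence all of $W$.
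\end{proof}

Fix a general plane $\Pi\subset B$. The lines in $\Pi$ through a general point form a pencil, whose monodromy group is all of $G$ by \cite[Lemma 3.1]{FWZ4} and Bertini's theorem.

\begin{prop}\label{prop-roots}
Suppose that $\Gamma\ne0$.
\begin{enumerate}
\item $H^1(\D,\Lambda)=0$ for the nearby disc at any singular point of $\Delta\cap\Pi$.
\item Let $\tau$ be the monodromy around a non-linear component of $\Delta$. There are a basis $\{v\}$ of $(\tau-1)\Lambda$ and positive integers $e_v$ such that the $\theta(v,\cdot)/e_v$ form a basis of $(\tau-1)\Lambda^*$. To each $v$ corresponds a vector $\alpha_v\in R$ of norm $2e_v$. The monodromy of $H$ around a tangent line is the product of the one or two reflections in the $\alpha_v$, and these monodromies generate $G$.
\item The $\alpha_v$ generate an irreducible reduced root system of rank $r$, not of type $\mathsf G_2$, $\mathsf F_4$ or $\mathsf E_8$. Its root and weight lattices satisfy $Q\subseteq R\subsetneq\pr_W(H)\subseteq P$.
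\end{enumerate}
\end{prop}

\begin{proof}
(1) The composition $H^1_c(\D,\Lambda)\to H\to H^1(\D,\Lambda)$ is an isomorphism, and the kernel of the second map is orthogonal to the image of the first. So this image is an orthogonal summand of $H$. It lies in $R$, as $T$ restricts to zero on $\D$. By Lemma \ref{lem-summand} it vanishes.

(2) By (1), lines through singular points of $\Delta\cap\Pi$ have trivial monodromy on $H$. The other special lines of the pencil are simple tangents. Near one of them, two points of $L\cap\Delta$ with the same monodromy $\tau$ come together. For $v\in N=(\tau-1)\Lambda$, let $\alpha_v\in H$ be the class of the short path joining them, with coefficient $v$. Then
\begin{equation}\label{root}
(\alpha_v,H)\subseteq\theta(v,\Lambda),\qquad (\alpha_v,\alpha_v)=\pm2\theta(v,u)\quad\text{if }(\tau-1)u=v .
\end{equation}
The monodromy $g$ is a half twist, which reverses the path. It sends $\alpha_v$ to $-\alpha_{\tau^{\pm1} v}$ and fixes the orthogonal complement of these classes. In particular $\alpha_v\in R$.

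The lattice $N$ is saturated, $\tau-1$ identifies $\Lambda/\Lambda^\tau$ with $N$, and $(\tau-1)\Lambda^*$ is dual to $\Lambda/\Lambda^\tau$. In type I, take a generator $v$ of $N$ and set $e_v=|\theta(v,u)|$.

In the other types, $N\cong\Z[\zeta]$ with $\tau$ acting as a root of unity $\zeta$, and $\Lambda/\Lambda^\tau\cong(\zeta-1)^{-1}\Z[\zeta]$ has basis $1$, $u=(\zeta-1)^{-1}$. Take $v=1$ and $v'=\zeta-1$, with $e_v=|\theta(v,u)|$ and $e_{v'}=|\theta(v',v)|=|\zeta-1|^2e_v$. Then $\theta(v,\Lambda)=e_v\Z$, and $\theta(v',\Lambda)=\theta(v,N)=e_{v'}\Z$ because $(\bar\zeta-1)/(\zeta-1)$ is a unit. In the basis $1,u$ the two normalized covectors are $(0,\pm1)$ and $(\pm1,*)$, so they form a basis. The product of the two reflections is multiplication by $(\zeta-1)/(\bar\zeta-1)=-\zeta$, or by its inverse. This proves (2).

(3) By \eqref{root}, the reflection in $\alpha_v$ preserves $H$. If $\alpha_v$ were not primitive, then $\alpha_v/2$ would span an orthogonal summand of $H$, contrary to Lemma \ref{lem-summand}. So the $\alpha_v$ generate a reduced root system, whose coroots are integral on $H$. Its Weyl group contains $G$. Since $W$ is non-zero and irreducible, the root system is irreducible of rank $r$. Finally $P\ne Q$, because $\Gamma\neq0$.
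\end{proof}

The root system does not see the hyperplanes contained in $\Delta$. The next lemma will allow us to ignore them.

\begin{lemma}\label{lem-nonlinear}
Suppose that $\Gamma\neq0$, and let $K$ be a non-zero local subsystem of $\Lambda/p$ or of $\Lambda^*/p$. Then $K$ is ramified along a non-linear component of $\Delta$.
\end{lemma}

\begin{proof}
Otherwise $K|_\Pi$ extends to the complement of finitely many lines $L_i$. Suppose that $L_1,\dots,L_m$ are the lines through some point, and set $K_i=(\tau_i-1)K$ on the nearby disc. By Proposition \ref{prop-roots}(1), Lemma \ref{lem-disc} and \eqref{disc}, the map $\bigoplus N_i\to\Lambda$ is split injective, and likewise for $\Lambda^*$. So the $K_i$ are independent.

The product $z=\tau_1\cdots\tau_m$ is central in the local fundamental group of the complement of the lines, so it preserves $K_m$. For $v\in K_m$, the $i$-th term of
\[
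(z-1)v=\sum_i(\tau_i-1)\tau_{i+1}\cdots\tau_mv
\]
lies in $K_i$, and therefore vanishes for $i<m$. Thus $\tau_i$ acts trivially on $K_m$ for $i\neq m$. The same holds for the other indices by cyclic symmetry.

It follows that $K_i$ extends to a local subsystem on a neighborhood of $L_i$ minus the lines, ramified only along $L_i$. This neighborhood contains a general line, on which $K_i$ is ramified at one point at most, hence is constant. By Lemma \ref{lem-inv}(1), $K_i=0$. So $K$ is constant, which contradicts the same lemma.
\end{proof}

\section{The polarization}\label{sec-pol}

This section is devoted to the following theorem.

\begin{thm}\label{thm-pol}
Suppose that $b_2(X)\ge7$. If $\Gamma\neq0$, then $d=1$. If $\Gamma=0$, then $T$ is a rescaling of an even unimodular lattice, and $b_2(X)\equiv6\bmod8$.
\end{thm}

The proof rests on two integrality properties.

\begin{prop}\label{prop-poly}
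There are polynomials $F,F'$ of degree $n$, with leading coefficients $1/(d\,n!)$ and $d/n!$ up to sign, such that $F\big((x,x)/2\big)\in\Z$ for $x\in T$ and $F'\big((y,y)/2\big)\in\Z$ for $y\in T'$.
\end{prop}

\begin{proof}
For $y\in\ell^\perp$, the integer $\int_Xe^y\,\mathrm{td}(X)$ is a polynomial in $q(y)$ \cite{Hu}, whose leading term is given by \eqref{fujiki}. This defines $F'$.

By Proposition \ref{prop-lines}(2) and the $C^\infty$ version of \eqref{exp}, any $x\in T$ is the class of a $C^\infty$ section of $A$ over $B$. Let $t_x$ be translation by this section. As in Lemma \ref{lem-inv}, $t_x^*-1$ raises the Leray filtration. On $H^2(X)$, the isometry $t_x^*$ fixes $\ell$ and moves a class $M$ of fiber class $\theta$ by $\pm x$ modulo $\ell$. Up to the sign of $x$, it is therefore $\exp(\nu_x)$, where $\nu_x(\alpha)=q(\alpha,\ell)x-q(\alpha,x)\ell$. Here we identify $T_\Q$ with the classes in $\ell^\perp$ that vanish on $O$.

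The Lie algebra $\mathfrak{so}(H^2)$ acts on $H^*(X)$ by derivations, as part of the Looijenga--Lunts--Verbitsky algebra \cite{LL}. The ring automorphism $t_x^*\exp(-\nu_x)$ is trivial on $H^2$, so it commutes with that algebra. It is then unipotent, being a product of commuting unipotent operators. It is also semisimple, because it preserves the Hodge and Lefschetz decompositions and the Hodge--Riemann forms. Hence $t_x^*=\exp(\nu_x)$ on all of $H^*(X)$.

A non-isotropic $\alpha\in T_\Q$ satisfies $\alpha\cup[O]=0$. As $[O]$ has middle degree, the dual Lefschetz operator of $\alpha$ kills it too. Commutators of these operators span $\mathfrak{so}(T_\Q)$. So the integer $\int_X[O]\cup t_x^*[O]$ is an invariant polynomial in $x$, which we write as $F((x,x)/2)$.

Choose $M$ orthogonal to $T_\Q$. The classes $[O]$ and $M^n/(d\,n!)$ have the same image in $H^0(R^{2n}f_*\Q)=\Q$. Since $\nu_x$ raises the Leray filtration, $\nu_x^{2n+1}$ kills both, and $\nu_x^{2n}$ takes the same value on both. Now $\exp(\nu_x)M=M+x+\frac12(x,x)\ell$ and $O\cdot\ell^n=1$. This gives the degree and the leading coefficient of $F$.
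\end{proof}

Let $v=v_p$. The \emph{scale} of a quadratic $\Z_p$-lattice is the minimum of $v((x,y))$. We use standard facts on unimodular $\Z_p$-lattices \cite[\S\S92--93]{OM}. Such a lattice contains a hyperbolic plane if $p$ is odd and the rank is at least $3$, or if $p=2$ and it is even of rank at least $4$. For $p=2$, an even one has even rank, represents all units by $(x,x)/2$, and contains a hyperbolic plane after an unramified extension. An odd one of rank at least $5$ represents all of $\Z_2$ by $(x,x)$.

\begin{lemma}\label{lem-padic}
Let $F$ have degree $n$ and leading coefficient $c/n!$. Suppose that $F((x,x)/2)\in\Z_p$ on a $\Z_p$-lattice of scale $a$. Then:
\begin{enumerate}
\item $v(c)>-(a+1)n$;
\item if $p=2$ and $v((x,x))=a$ for some $x$, then $v(c)\ge-an$;
\item if $(x,x)/2$ takes all values in $p^i\Z_p$, then $v(c)\ge-in$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (3), take the $n$-th finite difference of $F$ with step $p^i$. Next, the finite difference of $F((x,x)/2)$ in the directions $x_1,\dots,x_{2n}$ is $c\sum\prod(x_i,x_k)$, summed over perfect matchings. This multilinear form is integral, and remains so after extension of scalars.

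If some $x$ has $v((x,x))=a$, as is always the case for $p$ odd, then $c\,(2n-1)!!\,p^{an}$ is integral. Otherwise an unramified extension provides isotropic $x,y$ with $v((x,y))=a$, and $c\,n!\,2^{an}$ is integral. This proves (1) and (2), since $v_p((2n-1)!!)<n$ and $v_2(n!)<n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-pol}]
By continuity, Proposition \ref{prop-poly} holds over $\Z_p$. Recall that $t\ge5$.

\emph{Suppose that $\Gamma=0$.} Then $T'$ is dual to $T$. Let $a\le a'$ be the smallest and largest scales in a Jordan decomposition of $T\otimes\Z_p$, so that $T'$ has scale $-a'$. Lemma \ref{lem-padic}(1), applied to $F$ and $F'$, gives
\begin{equation}\label{squeeze}
(a'-1)n<v(d)<(a+1)n .
\end{equation}
Hence $a'\le a+1$. If $a'=a+1$, one of the two Jordan components has rank at least $3$. Parts (2) and (3) of the lemma then give $v(d)\le an$ or $v(d)\ge a'n$, against \eqref{squeeze}. So $a'=a$. If $p=2$ and the rescaled lattice is odd, part (3) gives $v(d)\le(a-1)n$, again a contradiction. Thus $T$ is a rescaled even unimodular lattice, and its signature $t-4$ is divisible by $8$.

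\emph{Suppose that $\Gamma\ne0$.} Let $p^a$ be the $p$-part of the exponent of $\Lambda^*/\theta\Lambda$. Apply Lemma \ref{lem-nonlinear} to the images of
\[
\theta:\Lambda/p\to\Lambda^*/p\qquad\text{and}\qquad p^a\theta^{-1}:\Lambda^*/p\to\Lambda/p ,
\]
which are non-zero. By Proposition \ref{prop-roots}(2), one of the integers $e_v$ is prime to $p$, and one is divisible by $p^a$. The norms of two roots differ at most by a factor $2$. So if $d>1$, then $\Lambda^*/\theta\Lambda$ has exponent $2$, the root system has type $\mathsf B$ or $\mathsf C$, and $\Gamma=\Z/2$. As $\theta$ is primitive, $d=2^m$ with $0<m<n$.

In this case $2T'\subseteq T\subseteq T'$. Let $T'(2)$ denote $T'$ with the form doubled. Both $T$ and $T'(2)$ are integral, and Lemma \ref{lem-padic} applies to them with $c=\pm2^{-m}$ and $c=\pm2^{m-n}$. So both are even, and on neither does $(x,x)/2$ take all values in $\Z_2$. Let $t_1,t_2$ be the ranks of their forms modulo $2$. These are even, and at most $2$ since there is no hyperbolic plane.

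The pairing $T/2T\times T'/2T'\to\Z/2$ has corank one, because $\Gamma=\Z/2$. It vanishes on $2T'/2T\times T/2T'$, so it is block triangular. Its diagonal blocks are the form of $T$ on $T/2T'$ and the form of $T'(2)$ on $T'/T$. Each has corank at most one, so $t_1+t_2\ge t-2\ge3$. Hence $t_1=t_2=2$. Over $\Z_2$, the function $(x,x)/2$ now takes every value of even valuation on $T$, and every value of odd valuation on $2T'\subseteq T$. This is a contradiction.
\end{proof}

From now on we assume \eqref{hyp}. Then $\Gamma\neq0$ and $d=1$. Thus $\Lambda=\Lambda^*$, the lattice $H$ is unimodular, $T=T'$, and $\Gamma$ is the discriminant group of both $T$ and $R$. All roots have norm $2$, so the root system is $\mathsf A_r$, $\mathsf D_r$ ($r\ge4$), $\mathsf E_6$ or $\mathsf E_7$. Types III and IV do not occur over any component of $\Delta$, since there $e_{v'}>1$. The generators of $G$ are reflections, and rotations of order $3$ of subsystems $\mathsf A_2$.

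\section{Evaluation of sections}\label{sec-eval}

We now use the sections over lines to construct subvarieties of a very general fiber $A_b$. The lines through $b$ are parametrized by the projective space $\Sigma_b$ of lines in $T_bB=H^0(A_b,\Omega^1)$. Let $\pi:D_b\to\Sigma_b$ be the normal irreducible $G$-cover that trivializes $W$. Each $\mu\in R$ is a holomorphic section over each marked line. Evaluation at $b$ gives rational maps $e_\mu:D_b\dashrightarrow A_b$, additive and $G$-equivariant in $\mu$.

More generally, a \emph{lift} of $\mu\in W$ is a rational map $e_\mu$ from $D_b$ to an $A_b$-torsor, invariant under the stabilizer $G_\mu$, such that $Ne_\mu-e_{N\mu}$ is constant for some $N>0$. Let $Z_\mu$ be its image and $k(\mu)=\dim Z_\mu$. On a resolution of $D_b/G_\mu$, let $h$ be the pullback of the hyperplane class of $\Sigma_b$, and set
\[
c_i(\mu)=\int(e_\mu^*\theta)^i\,h^{n-1-i}.
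\]
Thus $c_0(\mu)$ is the cardinality of the orbit $G\mu$, and $c_i(\mu)>0$ for $i\le k(\mu)$. The sequence $c_i(\mu)$ is log-concave by the Khovanskii--Teissier inequalities. The class $e_{\mu*}h^{n-1-i}$ is integral and monodromy invariant, so (F1) shows that
\begin{equation}\label{divis}
c_i(\mu)\ \text{ is divisible by }\ n!/(n-i)! .
\end{equation}

\begin{lemma}\label{lem-c1}
$c_1(\mu)=\dfrac{n(\mu,\mu)}{r}\,c_0(\mu)$.
\end{lemma}

\begin{proof}
Let $\hat\Pi\to\P^1$ be the blow-up at $b$ of a general plane through $b$, and let $D\to\P^1$ be the induced $G$-cover. The blow-up formula and the Leray spectral sequence give
\[
IH^2(\Pi,V)\oplus V_b=IH^2(\hat\Pi,V)=(H^1(D)\otimes W)^G .
\]
On the left, the sum is orthogonal, the intersection form on $V_b$ is $\pm\theta$, and the projection to $V_b$ is restriction to the exceptional curve. On the right, the intersection form is $\pm1/|G|$ times the tensor product of the cup product and $(\,,)$. In these terms, restriction to the exceptional curve is $\eta\otimes\mu\mapsto\pm|G|^{-1}\int_D\eta\cup[e_\mu]$, where $[e_\mu]\in H^1(D)\otimes V_b$.

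The adjoint of this projection is $a\mapsto\pm\sum e_{w_i}^*a\otimes w_i$, for an orthonormal basis $w_i$ of $W_\R$, and it preserves the forms up to sign. Hence $\sum_i\deg_De_{w_i}^*\theta=n|G|$. The quadratic form $\mu\mapsto\deg_De_\mu^*\theta$ is $G$-invariant, so it equals $n|G|(\mu,\mu)/r$. Now divide by $|G_\mu|$.
\end{proof}

In particular, $e_\mu$ is non-constant for $\mu\ne0$. So for very general $y\in D_b$,
\begin{equation}\label{inj}
R\to A_b,\quad\mu\mapsto e_\mu(y),\quad\text{is injective.}
\end{equation}

\begin{lemma}\label{lem-conormal}
The map $(e_\mu,\pi)$ is birational from $D_b/G_\mu$ onto the projectivized conormal variety of $Z_\mu$.
\end{lemma}

\begin{proof}
For $\mu\in R$, the sections $\mu$ define a rational map to $X$ from a $\P^1$-bundle over a smooth projective variety. The pullback of $\sigma$ comes from the base of this bundle, so the sections lie in its kernel. Pairing a section with a tangent vector to $D_b$ shows that $e_\mu^*\xi=0$ at the points over $[\xi]\in\Sigma_b$. The same then holds for any lift. So the image lies in the conormal variety, and both are irreducible of dimension $n-1$. The map has degree one by \eqref{inj}.
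\end{proof}

\begin{lemma}\label{lem-lift}
If $r\ge3$, every weight $\mu\in P$ has a lift.
\end{lemma}

\begin{proof}
The maps $e_\mu$, $\mu\in Q$, form an equivariant map $D_b\dashrightarrow\Hom(Q,A_b)$, defined in codimension one. Pull back the isogeny $\Hom(P,A_b)\to\Hom(Q,A_b)$ to get a $G$-equivariant \'etale cover $\tilde D$. For each generator $g$ of $G$ we have $(g-1)Q=(g-1)P$. Indeed, as $r\geq 3$, the lattice $Q$ projects onto the weight lattice of any subsystem $\mathsf A_1$ or $\mathsf A_2$. So if $g$ fixes a point of $D_b$, it fixes all points of $\tilde D$ above it. Hence $\tilde D/G\to\Sigma_b$ is \'etale in codimension one, and it has a section. This gives an equivariant map $D_b\dashrightarrow\Hom(P,A_b)$.
\end{proof}

We write $\eps_i$ for the weights of the standard representation in types $\mathsf A$ and $\mathsf D$.

\begin{lemma}\label{lem-dim}
In type $\mathsf A_r$ with $r\ge3$, $k(\eps_i)=1$. In type $\mathsf D_r$, $k(\eps_i)\le2$.
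\end{lemma}

\begin{proof}
Let $m=2$ in type $\mathsf A$ and $m=3$ in type $\mathsf D$. For $\beta\in\bigwedge^mV_b^*$, consider the linear map from $W$ to $H^m$ of an equivariant resolution of $D_b$ defined by
\[
\eps_i-\eps_k\mapsto e_{\eps_i}^*\beta-e_{\eps_k}^*\beta\quad(\mathsf A),\qquad\qquad\eps_i\mapsto e_{\eps_i}^*\beta\quad(\mathsf D).
\]
It is $G$-equivariant; in type $\mathsf D$ this uses that $m$ is odd. Project to $IH^m(D_b)$, which does not affect holomorphic forms. As $b$ varies, we obtain a morphism of variations of Hodge structure $\bigwedge^mV^*\to IH^m(\Sigma_b,W)$, with $W$ placed in weight zero. By the decomposition theorem for $\mathrm{Bl}_bB\to\Sigma_b$, the target is a summand of
\[
IH^{m+1}(\mathrm{Bl}_bB,V^*)(1)=
\begin{cases}IH^3(B,V^*)(1)&m=2,\\ IH^4(B,V^*)(1)\oplus V_b^*(-1)&m=3.\end{cases}
\]
The summand $V_b^*(-1)$ has no $(3,0)$-part. The other summands are constant, so by (F1) any morphism to them kills $H^{m,0}(A_b)$.

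Let $\beta$ be a holomorphic $m$-form. In type $\mathsf D$ we get $e_{\eps_i}^*\beta=0$. In type $\mathsf A$ the form $e_{\eps_i}^*\beta$ is independent of $i$, so it descends to $\Sigma_b$ and again vanishes. Thus $k(\eps_i)<m$.
\end{proof}

\section{The classification}\label{sec-class}

In this section we prove Theorem \ref{thm1} for fibrations with a section, together with a statement on lattices that is needed for torsors.

\begin{thm}\label{thm-class}
The conclusion of Theorem \ref{thm1} holds for $X$, and $R=Q$.
\end{thm}

\subsection*{K3 surfaces}

\begin{prop}\label{prop-A}
If the root system is $\mathsf A_r$ with $r\ge3$, then case (1) of Theorem \ref{thm1} holds and $R=Q$.
\end{prop}

\begin{proof}
Since $W^G=0$, the group $G$ is transitive on the $r+1$ weights $\eps_i$, which have norm $r/(r+1)$. Lemma \ref{lem-c1} gives $c_1(\eps_1)=n$, so the curve $C_b=Z_{\eps_1}$ has minimal class. By Matsusaka's criterion, it is smooth of genus $n$ and $A_b$ is its Jacobian. By Lemma \ref{lem-conormal}, the points $e_{\eps_i}(y)$ form the canonical divisor $\pi(y)$, so $r+1=2n-2$. If $C_b$ were hyperelliptic, these points would split into pairs with the same sum, against \eqref{inj}.

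Let $\mc Z\subset X$ be the variety swept out by the sections $(r+1)\eps_1\in R$. By Lemma \ref{lem-conormal}, its general fiber is birational to $C_b$. For a general point $x=(b,c)$ of $\mc Z$, let $\varphi(x)\subset B$ be the hyperplane through $b$ whose tangent space annihilates $T_cC_b$. The form $\sigma|_{\mc Z}$ is non-zero, and its kernel at $x$ has dimension at most $n-1$. Every general line through $b$ in $\varphi(x)$ carries a section through $x$, tangent to this kernel. So the leaf of the kernel through $x$ has dimension $n-1$, and maps onto an open subset of $\varphi(x)$. Hence $\varphi:\mc Z\dashrightarrow B^\vee$ is constant on leaves, and its image $S_0$ has dimension at most two.

On $C_b$, the map $\varphi$ is the canonical embedding into the hyperplane dual to $b$. So $S_0$ is a surface with general hyperplane section $C_b$, and $\mc Z$ is birational to the universal hyperplane section. The form $\sigma$ descends to a non-zero holomorphic form on the minimal resolution $S$ of $S_0$. Let $H_S$ be the hyperplane class. By adjunction $K_S\cdot H_S=0$, so the effective divisor $K_S$ is contracted, and it vanishes by minimality. Since $h^0(H_S)\ge n+1=H_S^2/2+2$, the surface $S$ is a K3 surface and $B=|H_S|$. By \cite{SD}, $S_0$ has rational double points.

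Thus $\Q_{S_0}[2]$ is a simple perverse sheaf. By \cite{Br} and the decomposition theorem, the direct image of $\Q$ from the universal hyperplane section is $\Q\oplus IC(V)[-1]\oplus\Q[-2]$. By Lemma \ref{lem-inv}(3), all hyperplane sections of $S_0$ are irreducible. So $H_S$ is primitive.

The moduli space of sheaves on $S$ with Mukai vector $(0,H_S,1-n)$, for a general polarization, is then smooth of K3$^{[n]}$-type. It is birational to $X$ over $B$, so $X$ is of K3$^{[n]}$-type \cite{Hu}. The class $\ell$ corresponds to $\pm(0,0,1)$, and $\ell^\perp/\ell\cong H_S^\perp$ has discriminant $2n-2$. Hence $R$ has the same discriminant as $Q$.
\end{proof}

\subsection*{The theta divisor}
In all other cases $R=Q$ is automatic: a proper integral overlattice of $\mathsf A_1$, $\mathsf A_2$, $\mathsf D_r$, $\mathsf E_6$ or $\mathsf E_7$ would be unimodular, whereas $\Gamma\ne0$. So $R=Q$ always holds. We will use this twice, through the following lemma.

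\begin{lemma}\label{lem-modp}
Let $w\in H^1(U,\Lambda/p)$ be a class whose restriction to $L$ is trivial near each point of $L\cap\Delta$. Then $w$ is the reduction of an element of $T$.
\end{lemma}

\begin{proof}
The restriction of $w$ is a $G$-invariant element $x\in H^1(L,\Lambda/p)=H/p$, and it determines $w$. For a generator $g$ of $G$, the map $g-1$ is the projection to the weight lattice of a subsystem $\mathsf A_1$ or $\mathsf A_2$, followed by an isomorphism onto its root lattice. This root lattice is primitive in $H$. So $x$ is orthogonal to $Q$ modulo $p$. Since $Q=R$ is primitive in the unimodular lattice $H$, we get $x\in T/p$.
\end{proof}

\begin{prop}\label{prop-theta}
There is a projective deformation $f':X'\to B$ of $f$, locally isomorphic to $f$, with a prime divisor $\Theta$ of fiber class $\theta$ such that $q(\Theta)=-2$. Moreover,
\begin{equation}\label{rbound}
\delta\ge6n+18,\qquad r\ge n+3-\frac{12}{n+1}.
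\end{equation}
\end{prop}

\begin{proof}
The restriction of the Poincar\'e bundle to the diagonal is a line bundle $M_2$ on $X_U$, of fiber class $2\theta$ and trivial on $O$. Modulo $2$, its class is an element $w\in H^1(U,\Lambda/2)$. Each local monodromy fixes a theta characteristic, since modulo $2$ it is a transvection or has order $3$. So $M_2$ has a square root over each small punctured disc in $L$, and Lemma \ref{lem-modp} applies to $w$. Hence $M_2-y$ is divisible by $2$ on $X_U$ for some $y\in T$. Its half extends to a class $M\in H^2(X,\Z)$ of fiber class $\theta$, by the saturation used in Proposition \ref{prop-lines}.

The twists of $f$ by $H^1(B,\Omega^1_B)=\C$ form a family with periods $\sigma+s\ell$ \cite{AR}, all of whose members are K\"ahler \cite[Thm A]{Ab}. Let $X'$ be the member on which $M$ has type $(1,1)$. It is projective, as $q(M+k\ell)>0$ for large $k$. Since the fibers are integral, numerical equivalence on a general fiber implies it on every fiber (see \cite[proof of Prop. 6.16]{S}). So $M$ is relatively ample.

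We now follow R\'ios Ortiz \cite{RO}. The complex $Rf'_*M$ is a line bundle, so the Riemann--Roch polynomial has the form $\binom{q/2+s}{n}$. Its coefficients are positive \cite{J} and its constant term is $n+1$, so $s=n+1$. The twist $\Theta$ of $M$ with $f'_*\mc O(\Theta)=\mc O$ is effective, has no vertical component, and satisfies $q(\Theta)=-2$.

To see that $\Theta$ is prime, suppose that $(A_b,\theta)$ is a non-trivial product. By irreducibility of $V$, some local monodromy $\tau$ moves a factor. Then $\rk(\tau-1)>2$ or $\tau$ has eigenvalue $-1$, contrary to (F2).

The second coefficient of the Riemann--Roch polynomial gives
\[
c_2(X)\,\ell^{n-1}M^{n-1}=(6n+18)(n-1)! .
\]
Let $\mc C$ be the cokernel of $df$. In codimension two, the complex $0\to f^*\Omega^1_B\to T_X\to f^*T_B\to\mc C\to0$ is exact, since transversally it is the Koszul complex of the partial derivatives of a node or a cusp. So $c_2(X)\ell^{n-1}=\sum_s\rk(\tau_s-1)[Y_s]$, where $Y_s$ is the singular locus of $X_s$, for $s\in L\cap\Delta$. The normalization of $X_s$ is a flat $\P^1$-bundle over an abelian variety. Its conductor is anticanonical and pushes forward to $2[Y_s]$. If $M$ has degree $a\ge1$ on the rulings, then $M^n\cdot X_s=n!$ gives $M^{n-1}\cdot Y_s=(n-1)!/a$. Hence $\delta\ge6n+18$.

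By Beckmann and Song \cite{BS}, a \hk manifold with this Riemann--Roch polynomial has $b_2\le n+17+12/(n+1)$. The bound on $r=\delta-4n-t$ follows.
\end{proof}

By \cite[Cor. 3.6]{Mk1}, a dense open subset of the prime exceptional divisor $\Theta$ is fibered in curves of class $-2q(\Theta,\cdot)/q(\Theta)$. Each is a smooth rational curve or a pair of homologous ones. Here the class has degree one on $\ell$, so these rulings are sections over lines. A ruling is tangent to the characteristic foliation of $\Theta$. At a point of $\Theta_b$, its direction in $B$ is thus given by the Gauss map of $\Theta_b$, which is dominant. So a general line carries a ruling.

Consider the holomorphic sections of $X'_L$ whose class is orthogonal to $\langle\Theta,\ell\rangle^\perp$. They form a torsor under $R$. Monodromy acts on it, and preserves the degree on $\Theta$, which is a quadratic function. Taking the center of this function as origin, we identify the torsor with a $G$-stable coset $\Xi\subset W$ of $Q$. By the description of $g-1$ in Lemma \ref{lem-modp}, $\Xi\subset P$. Write $C_\mu$ for the section given by $\mu\in\Xi$, and let $C_\lambda$ be a ruling. Then
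\begin{equation}\label{degree}
\Theta\cdot C_\mu=\tfrac12\big((\mu,\mu)-(\lambda,\lambda)\big)-2 .
\end{equation}
Evaluating $C_\mu$ at $b$ gives a lift of $\mu$, and $Z_\lambda=\Theta_b$.

\begin{lemma}\label{lem-gap}
If $\mu\in\Xi$ and $k(\mu)=n-1$, then $(\mu,\mu)=(\lambda,\lambda)$ or $(\mu,\mu)\ge(\lambda,\lambda)+4$.
\end{lemma}

\begin{proof}
If $\Theta\cdot C_\mu<0$, the rational curves $C_\mu$ cover $\Theta$. As in Lemma \ref{lem-conormal}, they are tangent to the characteristic foliation. So they are the rulings, and $\Theta\cdot C_\mu=-2$.
\end{proof}

\begin{prop}\label{prop-D}
The root system is not of type $\mathsf D_r$.
\end{prop}

\begin{proof}
The orbit of $\eps_1$ spans $W$ and has sum zero, so it consists of all the $\pm\eps_i$. Thus $c_0(\eps_1)=2r$ and $c_1(\eps_1)=2n$. If $k(\eps_1)=2$, then $n\ge3$, and $c_2(\eps_1)\ge n(n-1)$ by \eqref{divis}. Log-concavity gives $r\le2n/(n-1)\le3$, which is false. So each $de_{\eps_i}$ has rank one.

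At a very general point of $D_b$ over $[\xi]$, the differential $de_\mu=\sum\mu_i\,de_{\eps_i}$ takes values in $\xi^\perp$. Its determinant $\psi(\mu)$ is non-zero exactly when $k(\mu)=n-1$. The polynomial $\psi$ is homogeneous of degree $n-1$ and has degree at most one in each $\mu_i$. It is non-zero, since $\psi(\lambda)\neq0$. By \eqref{rbound} and $r\ge4$, we have $r\ge n+1$. Call a number \emph{attained} if it is the norm of some $\mu\in\Xi$ with $\psi(\mu)\ne0$. By Lemma \ref{lem-gap}, if $m$ is the least attained number, then $m+2$ is not attained.

Suppose that $\Xi\subset\Z^r$, so that $\Xi$ consists of the vectors whose norm has a given parity. Attained numbers are at least $n-1$. Let $I$ be the support of a monomial of $\psi$, and set $\mu_I=\sum_{i\in I}\eps_i$. Choose $i\in I$ and distinct $k,l\notin I$. Averaging over signs shows that $\psi$ is non-zero at
\[
\mu_I,\qquad\mu_I\pm\eps_k,\qquad\mu_I\pm\eps_k\pm\eps_l,\qquad\mu_I+\eps_i ,
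\]
for suitable signs. These vectors have norms $n-1,n,n+1,n+2$, which is a contradiction for either parity.

Suppose that $\Xi$ is half-integral. Split the cube $\{\pm\frac12\}^r$ into the half $E$ contained in $\Xi$ and its complement $E'$. Let $u^i$ denote the vertex $u$ with its $i$-th sign changed. Tripling the $i$-th entry of $u\in E'$ gives a vector in $\Xi$ of norm $r/4+2$, at which $\psi$ equals $2\psi(u)-\psi(u^i)$.

If $\psi|_E\ne0$, all these values vanish. Then $\psi$ is a constant $c\neq0$ on $E'$ and equals $2c$ on $E$. This is impossible, since the average of $\psi$ over the cube is $\psi(0)=0$. So $\psi|_E=0$. Then $\psi|_{E'}\neq0$, and $m=r/4+2$. Tripling two entries of $u\in E$ gives a vector in $\Xi$ of norm $m+2$, at which $\psi$ equals $-2(\psi(u^i)+\psi(u^k))$. This vanishes for all $i\ne k$, so $\psi|_{E'}=0$, a contradiction.
\end{proof}

\subsection*{Cubic fourfolds}

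\begin{lemma}\label{lem-mult}
Let $\mu\in\Xi$ satisfy $\Theta\cdot C_\mu=-s\le-3$. Then $\Theta_b$ has multiplicity at least $s$ along $Z_\mu$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem-gap}, $k(\mu)\le n-2$. Choose a general point $x\in Z_\mu$ and a general plane $\Pi'\ni b$ whose directions are conormal to $Z_\mu$ at $x$. By Lemma \ref{lem-conormal}, a general line through $b$ in $\Pi'$ is a general line of $B$, and carries exactly one section in the orbit of $\mu$ passing through $x$. These sections sweep out a rational section over $\Pi'$. It is regular over $U$, and outside a finite set it is regular and lies in the smooth locus of $f'$. It pulls $\mc O(\Theta)$ back to $\mc O(-s)$.

Let $m$ be the generic multiplicity of the fibers of $\Theta$ along this section. The leading term of the equation of $\Theta$ in the vertical directions is a non-zero section of $\Sym^m(T_B|_{\Pi'})(-s)$. Since $T_B|_{\Pi'}=T_{\P^2}\oplus\mc O(1)^{n-2}$ and $H^0(\Sym^iT_{\P^2}\otimes\mc O(-i-1))=0$, we get $m\ge s$.
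\end{proof}

We recall what is known about triple points \cite{CM,CML}. If the theta divisor of an indecomposable principally polarized abelian variety of dimension $n\le5$ has a point of multiplicity at least $3$, then $n=5$, and there are finitely many such points, all of multiplicity $3$. The abelian variety is then a hyperelliptic Jacobian or the intermediate Jacobian of a smooth cubic threefold. In the second case, the projectivized tangent cone is the cubic itself, in the embedding given by Griffiths residues \cite{Be}.

\begin{prop}\label{prop-E}
If the root system is $\mathsf E_6$ or $\mathsf E_7$, then case (2) of Theorem \ref{thm1} holds.
\end{prop}

\begin{proof}
By \eqref{rbound}, $n\le5$. Suppose first that $\lambda$ has minimal norm in $\Xi$. It is non-zero, hence minuscule. By Lemma \ref{lem-c1},
\[
c_0(\lambda)\le27,\quad \frac{c_1(\lambda)}{c_0(\lambda)}=\frac{2n}9\qquad\text{or}\qquad
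c_0(\lambda)\le56,\quad \frac{c_1(\lambda)}{c_0(\lambda)}=\frac{3n}{14}.
\]
The Gauss map of $\Theta_b$ is given by sections of $\mc O(\Theta_b)|_{\Theta_b}$. So $e_\lambda^*\theta-h$ is effective and $c_1\ge c_0$, which forces $n=5$. Log-concavity then gives $c_4\le c_0(c_1/c_0)^4<74$, whereas $c_4\ge120$ by \eqref{divis}.

So some $\mu\in\Xi$ has smaller norm than $\lambda$, and $\Theta\cdot C_\mu\le-3$ by \eqref{degree}. By Lemma \ref{lem-mult} and the results just recalled, $n=5$, $\Theta\cdot C_\mu=-3$, and $Z_\mu$ is a point. Thus $\mu=0$, and these points form a rational section of $f'$. As in Lemma \ref{lem-mult}, the tangent cones along it define a non-zero element of $H^0(B,\Sym^3(T_B(-1)))$. This is a cubic form $\Phi$ on $B^\vee$. The hyperplane section $Y_b$ of $Y=\{\Phi=0\}$ is the projectivized tangent cone to $\Theta_b$.

In a hyperelliptic Jacobian of dimension five, a general fiber of the Gauss map of the theta divisor is a translate of a set $\{\pm p_1\pm\dots\pm p_4\}$. Its differences generate a group of rank at most $4$, against \eqref{inj}. So $Y_b$ is smooth and $A_b\cong J(Y_b)$.

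Residues identify the Lie algebra of $J(Y_b)$ with $\Omega^1_{B,b}$. The period lattice then consists of closed $1$-forms, as in \cite{DM}: they are the differentials of the integrals of $\Omega_{\P^5}/\Phi^2$ over $5$-chains with boundary in the moving hyperplane. Since the tangent cones agree, we can choose the isomorphism $A_b\cong J(Y_b)$, uniquely up to sign, so that its differential is a scalar $c(b)$. The forms $\gamma$ and $c\gamma$ are both closed for every local section $\gamma$ of $\Lambda$. So $c$ is constant, and the isomorphism is defined over the function field of $B$.

The singularities of $Y$ are isolated, as $Y_b$ is smooth. Let $\mu_x$ and $\mu'_x$ be the Milnor numbers of $Y$ and of a general hyperplane section at a singular point $x$. A general pencil has $48-\sum(\mu_x+\mu'_x)$ nodal members away from these points \cite{La}. The member through $x$ contributes at most $\mu'_x$ to $\delta$. Hence $\delta\le48-\sum\mu_x$, and \eqref{rbound} shows that $Y$ is smooth. So $X$ is birational to the compactification of the intermediate Jacobian fibration of $Y$, which is of OG$10$-type \cite{LSV,S2}. By \cite{Hu}, so is $X$.
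\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-class}]
We have seen that $d=1$ and $R=Q$. By Propositions \ref{prop-A}, \ref{prop-D} and \ref{prop-E}, only the case $r\le2$ remains. Then $n=2$ by \eqref{rbound}, and $X$ has integral classes with $\int\ell^4=0$ and $\int\ell^2M^2=2$. Such a fourfold is of K3$^{[2]}$-type by \cite[Thm 1.5]{DHMV}.
\end{proof}

\section{Applications: torsors and deformation type}\label{sec-tors}

We return to a fibration $f:X\to B$ as in Theorem \ref{thm1}, which need not have a section. Let $\bar A$ be the compactification of its relative Albanese, to which the previous sections apply.

\begin{prop}\label{prop-H2}
$H^2(B,\Lambda)=0$.
\end{prop}

\begin{proof}
By Lemma \ref{lem-neron}, $H^1(B,\Lambda/p)$ embeds in $H^1(U,\Lambda/p)$. By Lemma \ref{lem-modp} and Proposition \ref{prop-lines}(2), the map $H^1(B,\Lambda)\to H^1(B,\Lambda/p)$ is onto for every $p$. So $H^2(B,\Lambda)$ is torsion free. By Lemma \ref{lem-inv}(3), $H^2(B,\Lambda)\otimes\Q$ embeds in $IH^2(B,V)$, which is a summand of $H^3(\bar A,\Q)$. This group vanishes for K3$^{[n]}$-type, and for OG$10$-type by \cite{dCRS}.
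\end{proof}

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2}]
By \eqref{exp} and Proposition \ref{prop-H2}, the Shafarevich--Tate group $H^1(B,\mc A)$ is a quotient of $H^1(B,\Omega^1_B)=\C$, so it is connected. The manifold $X$, and the compactification of any quasi-projective $A$-torsor, are obtained by regluing $\bar A$ along the class of the torsor. They are therefore all members of the smooth family over $\C$ used in Proposition \ref{prop-theta}. The members of this family have the same underlying $C^\infty$ fibration \cite{AR}, so the zero section of $\bar A$ gives a $C^\infty$ section of $f$. This proves Theorem \ref{thm2}. Theorem \ref{thm1} now follows from Theorem \ref{thm-class} applied to $\bar A$.
\end{proof}

\end{document}
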